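\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newfont{\cyr}{wncyr10 scaled 1100}
\newcommand{\Sha}{\mbox{\cyr{X}}}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cl}{\mathcal}
\newcommand{\fr}{\mathfrak}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\cyc}{\chi_{\rm cyc}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ord}{ord}
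\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tam}{tam}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title[On the order of Selmer groups]{On the order of Selmer groups for elliptic curves over ray class fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G05, 11G40}
\keywords{elliptic curves, Selmer groups, Birch and Swinnerton-Dyer formula}

\begin{abstract}
Let $E_{/\Q}$ be an elliptic curve without complex multiplication and let $\varrho$ be an odd two-dimensional Artin representation of conductor $M$, for instance one induced from a ray class character of an imaginary quadratic field. Suppose that $L(E,\varrho,1)\neq0$. We prove that, at every prime $p$, the length of the $\varrho$-twisted Selmer group of $E$ is at most the valuation of $C_EM^AL(E,\varrho,1)/\Omega$, where $C_E$ depends only on $E$ and $A$ is absolute. For $p\nmid C_EM$ this is the upper bound predicted by the Birch and Swinnerton-Dyer formula. It follows that the order of the Shafarevich--Tate group of $E$ over an abelian extension of an imaginary quadratic field is, in analytic rank zero, polynomially bounded in the discriminant. We also show that the exact $p$-part of the formula ascends abelian $p$-extensions.
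\end{abstract}

\maketitle

\section{Introduction}

Fix an elliptic curve $E_{/\Q}$ without complex multiplication. Let $N$ be its conductor, $f$ its newform and $\omega_E$ a N\'eron differential, and put $\Omega:=\int_{E(\C)}|\omega_E\wedge\bar\omega_E|$. Let $\varrho$ be an odd two-dimensional Artin representation of $G_\Q$, possibly reducible, of conductor $M$. The basic example is $\varrho=\Ind_K^\Q\chi$, where $\chi$ is any finite order character of an imaginary quadratic field $K$. By Shimura \cite{Sh}, the number
\[ \cl L(E,\varrho):=L(E,\varrho,1)/\Omega \]
is algebraic.

Let $p$ be a prime and let $\OO$ be the ring of integers of a finite extension $\Phi$ of $\Q_p$ over which $\varrho$ is realized. Write $\ord$ for the normalized valuation of $\Phi$. Choose a stable $\OO$-lattice $W$ in $\varrho$ and set $X:=T_pE\otimes W$. We denote by $\Sel(E,W)$ the Bloch--Kato Selmer group \cite{BK} of $E[p^\infty]\otimes W^\vee$, and by
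\[ \tam(E,W):=\sum_{v\neq p,\infty}\len_\OO H^1_f(\Q_v,X)/H^1_{\rm ur}(\Q_v,X) \]
the valuation of the Tamagawa factors away from $p$. Our main result is the following.

\begin{teo}\label{main}
There are an absolute constant $A$ and an integer $C_E\geq1$, depending only on $E$, with the following property. If $L(E,\varrho,1)\neq0$, then for every prime $p$ and every lattice $W$
\[ \len_\OO\Sel(E,W)+\tam(E,W)\leq\ord\bigl(C_EM^A\cl L(E,\varrho)\bigr). \]
\end{teo}

No prime is excluded, and $M$ need not be prime to $N$. When $p\nmid C_EM$ the right hand side is $\ord\cl L(E,\varrho)$, and the conjecture of Bloch and Kato predicts equality. In this direction we prove that equality depends only on the residual representation.

\begin{teo}\label{congruence}
Let $\varrho,\varrho'$ be as in Theorem \ref{main}, of conductors $M,M'$, and let $p\nmid C_EMM'$. Suppose that their traces are congruent modulo the maximal ideal of $\OO$. Then equality holds in Theorem \ref{main} for $\varrho$ if and only if it holds for $\varrho'$.
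\end{teo}

The starting point of this paper is the theorem of Longo and Vigni \cite{LV}, which builds on Bertolini--Darmon \cite{BD}. They take a character $\chi$ of a ring class field $H_c$ of $K$ with $L(E/K,\chi,1)\neq0$, subject to conditions on $N$, and prove that $\Sel_p(E/H_c)\otimes_\chi\OO=0$ for almost all $p$. For $p\nmid[H_c:K]$ and $W=\Ind\chi$ one has $\Sel(E,W)\simeq\Sel_{p^\infty}(E/H_c)\otimes_\chi\OO$. Thus Theorem \ref{main} contains their result, extends it to arbitrary characters, and bounds the Selmer group at the remaining primes. The other closely related results are as follows.
\begin{itemize}
\item For ring class characters, Nekov\'a\v r \cite{Ne12} proved finiteness at the remaining primes. Bertolini, Longo and Venerucci \cite{BLV} obtained exact formulas for characters of the anticyclotomic $\Z_p$-extension, for good primes $p\geq5$ satisfying further hypotheses.
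\item For reducible $\varrho$, finiteness of the Selmer group is due to Kato \cite{Ka}.
\item For irreducible $\varrho$, Bertolini, Darmon and Rotger \cite{BDR} proved that the $\varrho$-part of the Mordell--Weil group is finite. Kings, Loeffler and Zerbes \cite[\S11]{KLZ} proved finiteness of the $p$-primary Selmer group, and a divisibility in the main conjecture, at good ordinary primes satisfying regularity and big image hypotheses. See also Cauchi--Lei \cite{CL}.
\end{itemize}

Since Theorem \ref{main} is uniform in $p$ and $\varrho$, it bounds entire Shafarevich--Tate groups. Let $F$ be a finite abelian extension of an imaginary quadratic field $K$, let $d_F$ be its discriminant and let $c_w$ be the Tamagawa numbers of $E/F$. The number $\cl L(E/F):=|d_F|^{1/2}L(E/F,1)/\Omega^{[F:K]}$ is rational by \cite{Sh}.

\begin{teo}\label{fields}
If $L(E/F,1)\neq0$, then $E(F)$ and $\Sha(E/F)$ are finite and
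\[ \#\Sha(E/F)\ll_E|d_F|^{A'} \]
with $A'$ an absolute constant. Moreover, for every $p\nmid C_Ed_F$,
\begin{equation}\label{bsd}
\ord_p\Big(\#\Sha(E/F)\prod_wc_w\Big)\leq\ord_p\cl L(E/F).
\end{equation}
\end{teo}

The first assertion is a bound of the kind conjectured by Goldfeld and Szpiro \cite{GS}, with the field varying instead of the curve. Equality in \eqref{bsd} is the $p$-part of the Birch and Swinnerton-Dyer formula for $E/F$.

\begin{teo}\label{ascent}
Suppose that $L(E/F,1)\neq0$ and $p\nmid C_Ed_F$. Let $F'/K$ be the largest subextension of $F/K$ of degree prime to $p$. The $p$-part of the Birch and Swinnerton-Dyer formula holds for $E/F$ if and only if it holds for $E/F'$.
\end{teo}

The formula for $E/K$ is known at ordinary $p\nmid C_Ed_K$ by \cite{Ka,SU,BCS}, and it has been announced for all $p$ in \cite{OA}. Whenever it holds, Theorem \ref{ascent} gives the exact formula over the abelian $p$-extensions $F$ as above, whether $p$ is split or inert in $K$. We do not prove equality in Theorem \ref{main} in general, and the factor $C_EM^A$ is not optimal.

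The proofs use twists of $\varrho$ by Dirichlet characters of $p$-power order which are \emph{trivial at $p$}. Letting their conductors vary, we patch the twisted $L$-values into a power series $\theta$ and the Selmer complexes into a complex with determinant $\delta$. The local condition at $p$ is constant in this family, so the reduction type of $E$ and the ramification of $\varrho$ play no role. We show that $\delta$ divides $\theta$ up to a power of $p$, and then estimate that power separately on the two sides. In place of Kolyvagin derivatives we use the fact that Selmer classes can be obstructed from deforming (Section \ref{obs-sec}).

Several ideas are borrowed. The patching is that of Taylor--Wiles, in the form for complexes of \cite{CG}; Sweeting \cite{Sw} applied ultrafilters to Euler systems. The series $\theta$ is a horizontal $p$-adic $L$-function in the sense of Kriz and Nordentoft \cite{KN}, and our obstruction is a tame height pairing in the style of Mazur and Tate. The cohomology classes are variants of the Beilinson--Flach elements of \cite{BDR,LLZ,KLZ}, and their reciprocity law is modelled on Kato's \cite{Ka}. To have them at every prime we use theorems of Pan \cite{Pan} and of Calegari, Dimitrov and Tang \cite{CDT}, together with $q$-expansions of cohomology classes in the spirit of \cite{AIS,CW}. Theorem \ref{congruence} follows the method of Greenberg and Vatsal \cite{GV}.

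\vskip2mm
\noindent\emph{Notation and conventions.} We fix embeddings of $\bar\Q$ in $\C$ and $\bar\Q_p$. Frobenius elements are arithmetic, also in the definition of $L$-functions. We write $T:=T_pE$, $\varpi$ for a uniformizer of $\OO$ and $k$ for its residue field. Our statements are insensitive to enlarging $\Phi$, and we do so freely; in particular, irreducible constituents are absolutely irreducible. The letter $H$ denotes a finite compositum of splitting fields of two-dimensional Artin representations, which splits all those under discussion. The letter $S$ denotes a sufficiently large finite set of primes, containing the divisors of $pN$ and the primes ramified in $H$. Tensor products of complexes are derived. We assume that $C_E$ is divisible by $6N$ and by the primes at which $G_\Q\to\GL_2(\Z_p)$ is not surjective, and we enlarge $C_E$ and $A$ finitely many times.

\section{Consequences of the Rankin--Selberg formula}

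Let $Q$ be square-free and prime to $S$, and let $\Gamma$ be a quotient of $p$-power order of $(\Z/Q\Z)^\times=\Gal(\Q(\mu_Q)/\Q)$. Write $[a]$ for the image of $a$ in $\Gamma$. Define $\theta_\Gamma\in\bar\Q[\Gamma]$ by
\[ \psi(\theta_\Gamma)=L_Q(E,\varrho\otimes\psi,1)/\Omega\qquad\text{for all characters $\psi$ of $\Gamma$,} \]
where the subscript means that the Euler factors at $Q$ are omitted. Put $\Sigma:=S$ if $p\mid NM$ and $\Sigma:=S\smallsetminus\{p\}$ otherwise, and define $\theta^\Sigma_\Gamma$ by omitting the factors at $\Sigma$ as well. The Gauss sum $\tau_\Gamma:=\sum_ae^{2\pi ia/Q}[a]^{-1}$ has augmentation $\pm1$. Hence it is a unit of $\Z_p^{\rm ur}[\Gamma]$, and of $\Z_p[\Gamma]$ if $[p]=1$.

\subsection{Test vectors}\label{test-subsec}

Let $Y_U$ be the modular curve over $\Q$ of level $U\subset\GL_2(\A_f)$. We normalize it so that the column vectors $xe_1+ye_2$ correspond to the Tate module of the universal elliptic curve. Put $P:=\bigl(\begin{smallmatrix}*&*\\0&1\end{smallmatrix}\bigr)$ and $n(x):=\bigl(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\bigr)$.

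By \cite{KW}, $\varrho^\vee$ is attached to a newform of weight one, which is an Eisenstein series if $\varrho$ is reducible. Let $\pi$ be the representation of $\GL_2(\A_f)$ that it generates, identified with its Kirillov model by $q$-expansion. Call $g\in\pi$ \emph{depleted} if it is the product of the spherical vector outside $S$ and a function in $C_c^\infty(\Q_S^\times)$. A Schwartz function $\varphi$ on $\A_f^2$ defines, by Hecke summation, the Eisenstein series of weight one
\[ E_\varphi(z):=\frac1{2\pi i}\sum_{(x,y)\in\Q^2\smallsetminus\{0\}}\frac{\varphi(x,y)}{x+yz}. \]
A \emph{datum} is a triple $(g,\varphi,\lambda)$, defined over $\Phi$ and of a level $U$ which is maximal outside $S$. Here $g$ is depleted, $\varphi_v=\mathbf 1_{\Z_v^2}$ for $v\notin S$, and $\lambda$ is a linear form on forms of weight two which factors through their $f$-isotypic part.

For $\ell\mid Q$, replace $\varphi_\ell$ by the characteristic function of $e_1+\ell^2\Z_\ell^2$, and call the result $\varphi_Q$. Put
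\[ \mathbf n_Q:=\prod_{\ell\mid Q}\Big(n(1/\ell)_\ell-\frac1\ell\sum_{j\bmod\ell}n(j/\ell)_\ell\Big). \]
At $\ell\mid Q$, both $\mathbf n_Qg$ and $\varphi_Q$ are fixed by the $\gamma\in\GL_2(\Z_\ell)$ with $\gamma e_1\equiv e_1\pmod{\ell^2}$ and $\det\gamma\equiv1\pmod\ell$. Take the trace of $(\mathbf n_Qg)E_{\varphi_Q}$ from this level down to $Y_U\otimes\Q(\mu_Q)$ and apply $\lambda$. This gives $\lambda_Q\in\Phi\otimes\Q(\mu_Q)$. By the $q$-expansion principle, its denominator is bounded independently of $Q$. Rankin's unfolding \cite[\S19]{Ja} yields
\begin{equation}\label{rankin}
\sum_{a\in(\Z/Q\Z)^\times}\sigma_a(\lambda_Q)[a]=\tau_\Gamma\cdot Z\cdot\theta_\Gamma
\end{equation}
up to an element of $\pm\Gamma$. Here $Z$ is a Laurent polynomial in the $[v]$, $v\in S$, which is independent of $Q$: it is a non-zero constant times the product of the local integrals at $S$, each divided by its $L$-factor. With column vectors the integral represents the $L$-function of $f\times\pi^\vee$, which is why $\varrho$ appears. At $\ell\mid Q$ the function $\varphi_Q$ reduces the local integral to one over $\Q_\ell^\times$. The Kirillov function of $\mathbf n_Qg$ is there an additive character of conductor $\ell$ restricted to $\Z_\ell^\times$, and this produces the Gauss sum.

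\begin{lemma}\label{test}
\begin{enumerate}
\item There are finitely many data whose polynomials $Z$ add up to $1$.
\item There are finitely many depleted vectors with the following property. For any non-empty open $\cl V\subset\Q_p^2\smallsetminus\{0\}$ they can be completed to data with $\varphi=\varphi_p\otimes\varphi^p$ and $\varphi_p$ supported in $\cl V$, whose polynomials add up to $1$ after setting $[p]=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The local $L$-factor at $v$ is a finite sum of local integrals \cite[\S14]{Ja}. These are invariant under simultaneous translation by $\SL_2(\Q_v)$, and the translates of $C_c^\infty(\Q_v^\times)$ span $\pi_v$. This proves (1).

For (2), make the same choice at $v\neq p$ and take $g_p=\mathbf 1_{\Z_p^\times}$. Choose $\gamma$ with $\gamma e_1\in\cl V$, and let $\varphi_p$ be the characteristic function of a small neighbourhood of $\gamma e_1$. The local integral is then a non-zero multiple of the integral, against a character of $\Q_p^\times$, of the product of the Kirillov functions of $\gamma^{-1}g_p$ and $\gamma^{-1}\lambda_p$. Take the latter function to be concentrated near a point where the former is non-zero.
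\end{proof}

By (1) and \eqref{rankin}, the elements $\theta_\Gamma$ have coefficients in $\Phi^{\rm ur}$, and in $\Phi$ if $[p]=1$. Their denominators are bounded independently of $Q$.

\subsection{Integrality}

We also need a bound on denominators that is uniform in $\varrho$.

\begin{prop}\label{integral}
For suitable $C_E$ and $A$, one has $C_EM^A\theta_\Gamma^\Sigma\in\bar\Z_p[\Gamma]$. In the situation of Theorem \ref{congruence}, the elements $\theta^\Sigma_\Gamma$ attached to $\varrho$ and $\varrho'$ are congruent modulo $\varpi$.
\end{prop}

\begin{proof}
Let $g_0$ be obtained from the newform of $\varrho$ by keeping only the terms of index prime to $\Sigma$ and $Q$. Put $R:=NMQ^2\prod_{v\in\Sigma}v^2$, and let $E_R:=E_\varphi$ with $\varphi$ the characteristic function of $e_1+R\widehat\Z^2$. The form $g_0(z+a/Q)E_R$ has level $\Gamma_1(R)$. Let $\lambda(a)$ be the coefficient of $f$ in its trace to $\Gamma_0(N)$. Since $\sum_a\psi(a)^{-1}g_0(z+a/Q)=\psi(\tau_\Gamma)\,g_0\otimes\psi$, the classical unfolding \cite{Sh} gives
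\[ \sum_a\lambda(a)[a]^{-1}=\alpha_E\,\tau_\Gamma\,\theta_\Gamma^\Sigma \]
with $\alpha_E\in\bar\Q^\times$ depending only on $E$. The denominator of the projection from $M_2(\Gamma_0(N))$ to the line of $f$ also depends only on $E$, and $2R^2E_R$ has integral expansions at all cusps.

It remains to bound the denominators of $g_0$ at all cusps. By the $q$-expansion principle, $\SL_2(\A_f^p)$ preserves the $p$-adic size of $q$-expansions. If $p\nmid R$ this proves the first assertion. It proves the second as well, on using a common $R$ for $\varrho$ and $\varrho'$.

Now let $p^m\Vert R$ with $m>0$, so that $m\leq3\ord_p(NM)$. Modulo $p^m$, any element of $\SL_2(\Z_p)$ has the form $b\,w\,n(x)$. Here $w$ is the Weyl element, $x\in p^{-m}\Z_p$, and $b$ is upper triangular with diagonal entries of valuation between $-m$ and $m$. The Kirillov function of $n(x)g_0$ at $p$ is a combination of characters $\eta$ of $(\Z/p^m\Z)^\times$, with coefficients in $p^{-m}\bar\Z_p$. By the local functional equation, the coefficients of $w\eta$ are those of the $\gamma$-factor of a twist of $\varrho$ by $\eta^{\pm1}$. This is an $\varepsilon$-factor of conductor at most $p^{2m}$ times a quotient of two Artin Euler factors, so the coefficients lie in $p^{-2m-2}\bar\Z_p$. Finally, $b$ costs a factor of at most $p^m$. The total denominator is a bounded power of $p^m$, as required.
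\end{proof}

\section{Local cohomology and Selmer complexes}\label{selmer-sec}

In this section $W$ is any $\OO$-lattice with an action of $\Gal(H/\Q)$. We put $X:=T\otimes W$ and $X^*:=X^\vee(1)$.

\subsection{The image of Galois}

\begin{lemma}\label{image}
There is an integer $c_E\geq1$, depending only on $E$, such that the span of $\{g-1\mid g\in G_H\}$ contains $c_E\End(T)$ for all $p$ and $H$. If $W\otimes\Phi$ is irreducible of dimension at most $2$, the span of $G_\Q$ contains $c\End_\OO(X)$ with $c=c_Ep^2$. One can take $c=c_E$ if $W/\varpi W$ is irreducible.
\end{lemma}

\begin{proof}
In a finite subgroup of $\GL_2(\C)$ any two $60$th powers commute. So $G_H$ contains the closed subgroup of $G_\Q$ generated by the commutators of $60$th powers. By Serre \cite{Se}, this subgroup has open image in $\SL_2(\Z_p)$ for all $p$, and full image for almost all $p$. This gives $c_E$.

It remains to consider the span of $G_\Q$ in $\End(W)$. It is everything if $W/\varpi W$ is irreducible. In rank two, choose $g,h$ which do not commute on $W$. Their commutator has eigenvalues $\zeta^{\pm1}$ for a root of unity $\zeta\neq1$. The determinant of $1,g,h,gh$ in $\End(W)$ is a unit times $(1-\zeta)^2$, which divides $p^2$.
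\end{proof}

From now on $c_E$ divides $C_E$.

\subsection{Selmer complexes}

Suppose that $[p]=[-1]=1$ in $\Gamma$, and let $X_\Gamma:=X\otimes\OO[\Gamma]$ with the diagonal action. Let $G_{SQ}$ be the Galois group of the maximal extension of $\Q$ unramified outside $S$, $Q$ and $\infty$. Choose a saturated submodule $\cl F\subset H^1(\Q_p,X)$. Define local conditions $\cl F_v\to R\Gamma(\Q_v,X_\Gamma)$ by
\[ \cl F_p:=\cl F[-1]\otimes\OO[\Gamma],\qquad \cl F_\infty:=H^0(\mathbb R,X)\otimes\OO[\Gamma],\qquad \cl F_\ell:=0\quad(\ell\mid Q), \]
and $\cl F_v:=R\Gamma(\mathbb F_v,X_\Gamma^{I_v})$ for $v\in S\smallsetminus\{p\}$. Write $\cl F_v^-$ for their cones. Following \cite{Ne06}, put
\[ \CC:={\rm Cone}\Big(R\Gamma(G_{SQ},X_\Gamma)\longrightarrow\bigoplus_v\cl F_v^-\Big)[-1],\qquad \CC^*:=R\Hom(\CC,\OO[\Gamma])[-3]. \]
There is a triangle $R\Gamma_c(X_\Gamma)\to\CC\to\bigoplus\cl F_v$. The compactly supported complex is perfect of Euler characteristic zero and commutes with base change, also for $p=2$ \cite{Fl}. Hence $\CC$ is perfect, of Euler characteristic $\rk W-\rk\cl F$. Unless we say otherwise, $\cl F=H^1_f(\Q_p,X)$, and then the Euler characteristic is zero.

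\begin{lemma}\label{basic}
Let $B$ be a finite $\OO[\Gamma]$-module, with Pontryagin dual $B^\wedge$.
\begin{enumerate}
\item The cohomology of $\CC\otimes B$ lies in degrees $0$ to $3$. Its $H^0$ embeds in $H^0(\Q,X\otimes B)$ and its $H^3$ is dual to $H^0(\Q,X^*\otimes B^\wedge)$.
\item $H^1(\CC^*\otimes B)$ is the group of classes in $H^1(G_{SQ},X^*\otimes B)$ which are orthogonal to $H^1(\cl F_v\otimes B^\wedge)$ for all $v$. Here $G_\Q$ acts on $B$ by the inverse of the tautological character.
\item The kernel of $H^1(\CC\otimes B)\to H^1(G_{SQ},X\otimes B)$ is a quotient of $\bigoplus_vH^0(\cl F_v^-\otimes B)$. The term at $p$ is zero and the term at $\infty$ is killed by $2$. The term at $v\in S\smallsetminus\{p\}$ is killed by $p^j$ and by $[v]^j-1$, for some $j\geq1$ depending only on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $\cl F_v^-\otimes B$ lie in degrees $\geq0$ and the $\cl F_v\otimes B$ in degrees $\leq1$. So (1) and (2) follow from Poitou--Tate duality for $H^2_c$ and $H^3_c$. For (3), note that $H^0(\Q_p,X)=0$ and $\cl F$ is saturated. Hence $\cl F_p^-$ is represented by free modules in degrees $1$ and $2$. The term at $\infty$ is killed by $2$ because its denominator contains the norms. The term at $v$ is the module of Frobenius invariants of ${\rm Tor}_1^\OO(H^1(I_v,X),B)$, and the torsion of $H^1(I_v,X)$ is finite.
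\end{proof}

We shall also use the complexes $R\Gamma_c(Y\otimes k[\Gamma])$, where $Y$ is an irreducible constituent of $X/\varpi X$. These are Selmer complexes over $k[\Gamma]$ with all $\cl F_v=0$. Parts (1), (2) and the first sentence of (3) hold for them too.

\subsection{Euler characteristics}\label{euler-subsec}

Suppose that $p\nmid2N$ is unramified in $H$, and let $L$ be a completion of $H$ above $p$. Then $\cl E:=E(L)\widehat\otimes\Z_p$ is cohomologically trivial over $\Gal(L/\Q_p)$. It contains the points of the formal group, which form a free module of rank one over the group ring, with finite index. Therefore
\begin{equation}\label{flat}
H^1_f(\Q_p,T\otimes W)=R\Gamma\bigl(\Gal(L/\Q_p),\cl E\otimes W\bigr).
\end{equation}
The right hand side is defined for finite modules $W$ too, and turns exact sequences into triangles.

Now let $p$ be arbitrary and take $Q=1$. If $\CC$ has finite cohomology, put
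\[ \mathsf e(W):=\sum_i(-1)^i\len H^i(\CC). \]

\begin{lemma}\label{euler}
Suppose that $\mathsf e(W)$ is defined.
\begin{enumerate}
\item One has $\len\Sel(E,W)+\tam(E,W)\leq\mathsf e(W)+2\rk X\cdot\ord c_E$, with equality if $p\nmid2c_E$.
\item If $W'\subset W$ has finite index, then $\mathsf e(W)\leq\mathsf e(W')+4\len(W/W')$. If $p\nmid2N$ is unramified in $H$, then $\mathsf e(W)=\mathsf e(W')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For odd $p$, duality gives an exact sequence
\[ 0\to H^1(\CC)\to H^1(\Q,X)_{\rm tors}\to\bigoplus_{v\neq p}H^1_f(\Q_v,X)/H^1_{\rm ur}(\Q_v,X)\to H^2(\CC)\to\Sel(E,W)^\wedge\to0. \]
For $p=2$ the real place replaces the second term by a subgroup and $\Sel(E,W)$ by a larger group. The modules $H^1(\Q,X)_{\rm tors}$ and $H^3(\CC)$ have at most $\rk X$ generators and are killed by $c_E$. This proves (1).

For (2), $R\Gamma_c$ of a finite module has trivial Euler characteristic by Tate's formula, and so does $R\Gamma(\mathbb F_v,-)$. Only $\cl F_\infty$ and $\cl F_p$ contribute to $\mathsf e(W)-\mathsf e(W')$. The first contributes at most $\len(X/X')$. The second contributes at most the length of the kernel of $H^1_f(X')\to H^1_f(X)$, which is again at most $\len(X/X')$. In the unramified case the contributions are $\len(W/W')$ and, by \eqref{flat}, $-\len(W/W')$.
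\end{proof}

\section{Admissible systems of primes}

Fix a non-principal ultrafilter on the positive integers. The words ``limit'' and ``almost all $n$'' refer to it.

\subsection{Admissible systems}

Let $\ell_{1,n},\dots,\ell_{r,n}$ be distinct primes outside $S$ which split completely in $H(\mu_{2p^n},p^{1/p^n})$, and let $Q_n$ be their product. Choose surjections $\mathbb F_{\ell_{i,n}}^\times\to\Z/p^n\Z$. They define
\[ \Psi_n:G_\Q\longrightarrow\Gamma_n:=(\Z/p^n\Z)^r, \]
with $[p]=[-1]=1$. Let $\Gamma_\infty:=\Z_p^r$, written multiplicatively with basis $\gamma_1,\dots,\gamma_r$, and let $\Lambda:=\OO[\![\Gamma_\infty]\!]$. For $v\in S$, the limit of the elements $[v]\in\Gamma_n$ is an element $[v]\in\Gamma_\infty$.

\begin{defi}
The system $(\ell_{i,n})$ is \emph{admissible} if $r\geq2$, if $[v]\neq1$ for all $v\in S\smallsetminus\{p\}$, and if $a_i:=\lim_na_{\ell_{i,n}}(f)\in\Z_p$ is different from $2$ for all $i$.
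\end{defi}

Let $\cl G:=\prod_nG_\Q$. It acts on $X$ by taking limits, and it has the character $\Psi:=\lim\Psi_n$ with values in $\Gamma_\infty$. Let $\cl N\subset\cl G$ consist of the sequences whose terms fix $H(E[p^\infty])\Q^{\rm ab}$. Let $z_i\in\cl G$ be a sequence of inertia elements at the $\ell_{i,n}$ with $\Psi(z_i)=\gamma_i$. It is central modulo $\cl N$ and acts trivially on $X$.

Call $\sigma=(\sigma_n)\in\cl G$ \emph{admissible} if the following three conditions hold: each $\sigma_n$ fixes $H(\mu_{p^\infty})$ and the $p$-power roots of the primes in $S$ and $Q_n$; the trace $a$ of $\sigma$ on $T$ is not $2$; and $\Psi(\sigma)\neq1$. Put
\[ P_\sigma:=1-a\Psi(\sigma)+\Psi(\sigma)^2\in\Lambda\smallsetminus\varpi\Lambda. \]
Choose new primes $\ell_n$ with Frobenius $\sigma_n$ in sufficiently large finite extensions. Adjoining them gives another admissible system, in which the new character is trivial on the decomposition groups at $S$, $Q_n$ and $\infty$. An \emph{enlargement} is the result of finitely many such steps.

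\begin{lemma}\label{exist}
Admissible systems exist. Given one, and a prime $\fr q$ of $\Lambda$ not containing $p$, there is an admissible $\sigma$ with $P_\sigma\notin\fr q$.
\end{lemma}

\begin{proof}
The second derived subgroup of $G_H$ fixes all roots of unity and all radicals of rational numbers. By \cite{Se}, multiplying by its elements makes the trace on $T$ take infinitely many values. So the conditions on traces can always be met.

By Kummer theory, some element fixes $H(\mu_{p^\infty},p^{1/p^\infty})$ and moves the $p$-power roots of every $v\in S\smallsetminus\{p\}$. The Chebotarev theorem then gives an admissible system. For the second claim, choose $g\in G_\Q$ with $\cyc(g)=1+p$. The element $gz_1g^{-1}z_1^{-1-p}$ fixes $H(E[p^\infty])$ and all $p$-power radicals of rational numbers, and its image under $\Psi$ is $\gamma_1^{-p}\neq1$.
\end{proof}

\subsection{Passing to the limit}\label{limit-subsec}

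The Selmer complexes for $(Q_n,\Gamma_n)$ are represented by minimal complexes of free modules of bounded ranks. The limits of their differentials define a perfect complex of $\Lambda$-modules, again denoted $\CC$. For a finite $\Lambda$-module $B$, the complex $\CC\otimes B$ is the one of Section \ref{selmer-sec} for almost all $n$. Morphisms and exact triangles pass to the limit in the same way.

The local cohomology at $\ell_{i,n}$ is killed by the square of the ideal $(\gamma_i-1,\det(1-\Fr\mid X\otimes\Lambda))$. This ideal has height at least two because $a_i\neq2$. Let $\fr a\subset\Lambda$ be the product of these squares and of the ideals $(p^j,[v]^j-1)$ from Lemma \ref{basic}(3). Then $\fr a$ has height at least two, and $2\fr a$ kills the kernel in Lemma \ref{basic}(3).

Let $\fr q$ be a prime of $\Lambda$ which does not contain every $\gamma_i-1$, or which does not contain $p$. By Lemma \ref{basic}(1), $\CC_{\fr q}$ is represented by a matrix, in degrees $1$ and $2$. For $\cl F=H^1_f$ this matrix is square. Let $\delta=\delta(W)\in\Lambda$ generate the characteristic ideal of $H^2(\CC)$, with $\delta:=0$ if this module is not torsion. Thus $\delta$ represents the determinant of $\CC$, and is compatible with base change. Let $\theta\in\Lambda[1/p]$ be the limit of the $\theta_{\Gamma_n}$ attached to $\varrho$.

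Suppose that we enlarge the system by $\sigma$, and mark the new objects with a prime, so that $\Lambda'=\Lambda[\![t]\!]$. There is a localization triangle
\begin{equation}\label{triangle}
\CC'\otimes_{\Lambda'}\Lambda\longrightarrow\CC\longrightarrow\bigl[X\otimes\Lambda\xrightarrow{\sigma-1}X\otimes\Lambda\bigr].
\end{equation}
If $W$ is a lattice in $\varrho$, it follows that, up to units,
\begin{equation}\label{restrict}
\delta'|_{t=0}=P_\sigma^2\,\delta,\qquad\theta'|_{t=0}=P_\sigma^2\,\theta.
\end{equation}
In the same way, at the trivial character $\theta(0)=\cl L(E,\varrho)\prod_i(2-a_i)^2$. If $\delta(0)\neq0$, then $\mathsf e(W)$ is defined and $\ord\delta(0)=\mathsf e(W)+\ord\prod_i(2-a_i)^2$. Hence
\begin{equation}\label{origin}
\ord\bigl(\theta(0)/\delta(0)\bigr)=\ord\cl L(E,\varrho)-\mathsf e(W).
\end{equation}

For a power series $h$, let $\mu(h)$ be the least valuation of a coefficient. By Gauss's lemma, $\mu$ is additive on products.

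\begin{prop}\label{mu-theta}
One has $\mu(\theta)\geq-\ord(C_EM^A)$.
\end{prop}

\begin{proof}
The limit of the $\theta^\Sigma_{\Gamma_n}$ is $\theta^\Sigma=\theta\prod_{v\in\Sigma}P_v([v])$, where the Euler polynomials $P_v$ have constant term $1$. If $[v]\neq1$, the powers of $[v]$ are linearly independent modulo $\varpi$, so $\mu(P_v([v]))\leq0$. If $p\notin\Sigma$ we conclude by Proposition \ref{integral}.

If $p\in\Sigma$, multiply an admissible $\sigma$ by an element which fixes $H\Q^{\rm ab}$ and moves the $p$-power roots of $p$. Adjoin the corresponding primes. The new system is not admissible, since now $[p]\neq1$. However, the limits $\theta'$ and $\theta'^\Sigma$ still exist, with coefficients of bounded denominator over the discrete valuation ring $\varprojlim_j(\text{ultrapower of }\OO^{\rm ur}/\varpi^j)$. The argument above bounds $\mu(\theta')$. Finally $\mu(\theta)\geq\mu(\theta')$, by the second formula in \eqref{restrict}.
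\end{proof}

\begin{lemma}\label{residual}
Suppose that $p\nmid2N$ is unramified in $H$, and let $P_v$ be the Euler polynomials of $L(E,W,s)$ at $s=1$. Up to units, the reduction modulo $\varpi$ of $\delta^\Sigma:=\delta\prod_{v\in S\smallsetminus\{p\}}P_v([v])$ depends only on the semisimplification of $W/\varpi W$.
\end{lemma}

\begin{proof}
For $v\in S\smallsetminus\{p\}$ the determinant of $\cl F_v^-$ is $P_v([v])$, because $H^1(I_v,X)=X_{I_v}(-1)$. So $\delta^\Sigma$ is the determinant of the Selmer complex with no condition at these primes. By \eqref{flat}, that complex is defined for finite $W$ too, and turns exact sequences into triangles.
\end{proof}

\section{Cohomology classes of weight one}

\subsection{Distributions and $q$-expansions}

Let $\Delta$ be a closed disc in the affine line over $\Q_p$. Let $\cl A_\Delta$ be the Banach space of functions $y^{-1}\phi(x/y)$ of the vector $xe_1+ye_2$, with $\phi$ rigid analytic on $\Delta$. Let $\cl D_\Delta$ be the $\Z_p$-dual of its unit ball, a profinite module. Small open subgroups of $\GL_2(\Q_p)$ act on both. So $\cl D_\Delta$ is an \'etale sheaf on $Y_U$ when $U$ is small.

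Let $c\in H^1(Y_U,\cl D_\Delta(1)\otimes W)$. Pull it back by the Tate curve with level structure $(\zeta_n,q^{1/n})$ over $R:=\OO_L(\!(q^{1/n})\!)[1/p]$, where $n$ and $L/\Q_p$ are large. The fundamental group of $R$ acts on the Tate module by
\begin{equation}\label{tate}
\sigma(xe_1+ye_2)=\bigl(\cyc(\sigma)x+\nu(\sigma)y\bigr)e_1+ye_2,
\end{equation}
where $\nu$ is the Kummer cocycle of $q$. Hence it fixes $y^{-1}$. Since $R$ is a principal ideal domain, Kummer theory identifies $c(y^{-1})$ with an element of $(R^\times\widehat\otimes\Z_p)\otimes W$. We define
\[ \mathbf a(c):=q\frac d{dq}\log c(y^{-1}). \]
Letting $\zeta_n$ vary, we regard $\mathbf a(c)$ as a series with coefficients in $D(W)\otimes\Q(\mu_n)$, where $D(W):=(W\otimes_{\Z_p}\bar\Q_p)^{G_{\Q_p}}$. The group $P(\A_f)$ acts on the tower of Tate curves by substitutions, and it permutes the discs $\Delta$. The map $c\mapsto\mathbf a(c)\,dq/q$ is equivariant for this action.

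\subsection{Siegel units}

The next construction is due to Kato \cite{Ka}.

\begin{prop}\label{siegel}
Let $\varphi$ be the characteristic function of a coset $(x_0,y_0)+m\widehat\Z^2$. Suppose that its $p$-component lies in the cone $\{y\neq0,\ x/y\in\Delta\}$. For small $U$ stabilizing the coset, there is $c_\varphi\in H^1(Y_U,\cl D_\Delta(1))$ with $\mathbf a(c_\varphi)=\alpha E_\varphi$, where $\alpha\neq0$ depends only on $\varphi_p$.
\end{prop}

\begin{proof}
By homogeneity we may take $x_0,y_0,m$ integral. Choose an integer $t\equiv1\pmod{6m}$ with $\ord_p(t-1)=\ord_p(6m)$. Consider the Siegel units ${}_tg=g_{x,y}^{t^2}/g_{tx,ty}$ of the torsion points $(xe_1+ye_2)/mp^n$, for $(x,y)\equiv(x_0,y_0)\pmod m$. They satisfy the distribution relation \cite[\S1]{Ka}. Their Kummer classes therefore form a class with values in measures on $(x_0,y_0)+m\Z_p^2$. Integration maps these measures to $\cl D_\Delta$, up to a factor depending only on $\varphi_p$.

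By the product expansion of Siegel units, the sum over $x$ of $q\frac d{dq}\log g_{x,y}$ is
\[ \frac{p^n}2B_2\Big(\Big\{\frac y{mp^n}\Big\}\Big)-\frac1m\sum_\pm\ \sum_{0<d\equiv\pm y\ (mp^n)}\ \sum_{j\geq1}d\,\zeta_m^{\pm jx_0}q^{jd/m}. \]
Multiply by $y^{-1}$, sum over $y$ and let $n\to\infty$. Then $d/y\to\pm1$, and we obtain the non-constant terms of $E_\varphi$. The constant terms agree as well, because the second regularized Bernoulli measure is $y$ times the first. The regularization contributes the factor $t^2-t$.
\end{proof}

\subsection{Classes attached to $\varrho$}

Let $\widetilde H$ be the completed $H^1$ of the curves $Y_{U,\bar\Q}$ with coefficients in $\Z_p(1)$, at a small tame level which is maximal outside $S$. We need two results.

\begin{itemize}
\item[(P)] Let $W$ be a lattice in an irreducible $\varrho$. The locally analytic vectors of $(\widetilde H\otimes W)^{G_\Q}[1/p]$ have the infinitesimal character attached to the Hodge--Tate weights $(0,0)$, which is that of $\cl A_\Delta$. One of them is non-zero and fixed by $n(\Z_p)$.
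\item[(CDT)] Let $h$ be a modular function for a subgroup of finite index of $\SL_2(\Z)$, holomorphic away from the cusps. If its $q$-expansion has coefficients in a number field and bounded denominators, then $h$ is modular for a congruence subgroup.
\end{itemize}

Statement (P) is proved in \cite[\S6]{Pan} for every irreducible pro-modular representation of these weights; see the proof of Theorem 6.4.7 there. It rests on Colmez's Kirillov model, and the restrictions for $p=2,3$ are removed in \cite{PT}. Forms of weight one are pro-modular, being $p$-adic limits of forms of higher weight. Statement (CDT) is \cite[Theorem 1.0.1]{CDT}, with the extension to number fields given in the same paper.

\begin{prop}\label{weight-one}
Let $W$ be a lattice in an irreducible constituent of $\varrho$. There is a non-zero $w\in D(W)$ with the following property. For every depleted $g$ there are a disc $\Delta$, a level $U$ maximal outside $S$, and a class $c\in H^1(Y_U,\cl D_\Delta(1)\otimes W)[1/p]$ such that $\mathbf a(c)=w\otimes g$.
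\end{prop}

\begin{proof}
It suffices to find one class $c$ for which $\mathbf a(c)$ is non-constant and satisfies the Hecke recursions of $\pi$ outside $S$. Indeed, $\mathbf a(c)$ is then described by a non-zero $D(W)$-valued function on $\Q_S^\times$. Differences of unipotent translates give a non-zero function of compact support. Since $C_c^\infty(\Q_S^\times)$ is an absolutely irreducible $P(\Q_S)$-module, the span of the translates contains some $w\otimes C_c^\infty(\Q_S^\times)$.

Suppose first that $\varrho=\eta_1\oplus\eta_2$. Average the classes of Proposition \ref{siegel} over scalar multiples of a small coset, against the odd character $(\eta_1/\eta_2)^{\pm1}$. Then multiply by a generator of $H^0(Y_U,W)$. For the appropriate sign the $q$-expansion is a non-zero vector of $\pi$.

Now let $\varrho$ be irreducible. On the vectors of (P) fixed by $n(\Z_p)$, the Casimir relation reads $(\mathsf h+1)^2=0$, where $\mathsf h$ is the standard Cartan element of $\fr{sl}_2$. So there is a vector $v\neq0$ on which the upper triangular Lie algebra acts as it does on $y^{-1}$. Let $\mathsf f$ be the lower nilpotent element acting as $-x\partial_y$. Since $v$ is locally analytic, $\|\mathsf f^jv/j!\|$ grows at most geometrically. Hence $x^jy^{-1-j}\mapsto\mathsf f^jv/j!$ extends to a continuous map $\cl A_\Delta\to(\widetilde H\otimes W)[1/p]$ for large $\Delta$. By the Iwahori decomposition it sends $\gamma y^{-1}$ to $\gamma v$ for $\gamma$ near $1$. These functions span a dense subspace, so the map is equivariant for a small $U_p$. We scale it to be integral.

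Apply the Hochschild--Serre sequence of the $p$-power tower to the finite quotients of $\cl D_\Delta$. The kernel and cokernel of restriction to the tower come from its $H^0$, on which the group acts through the determinant. So they are killed by $T_\ell^2-(\ell+1)^2S_\ell$ for $\ell\notin S$. By the Eichler--Shimura relation, $T_\ell$ and $\ell S_\ell$ act on $v$ by the trace and determinant of $\varrho^\vee(\Fr_\ell)$. Since $(\ell+1)^2/\ell>4$, the operator above acts on $v$ by a non-zero scalar. Thus a multiple of $v$ comes from a Galois invariant Hecke eigenclass in $H^1(Y_{U,\bar\Q},\cl D_\Delta(1)\otimes W)$. There are no non-zero translation invariant distributions, so this class descends uniquely to a class $c$ on $Y_U$. By equivariance, $\mathbf a(c)$ satisfies the required recursions.

Suppose that $\mathbf a(c)$ is constant. Then $c(y^{-1})$ is built from constants and powers of $q$. Let $v'\in\widetilde H$ be a coordinate of $v$, and let $m\geq1$. On a component of some modular curve, $v'\bmod p^m$ is the torsor of $p^m$-th roots of a regular function $u$ whose divisor is divisible by $p^m$.

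We claim that $u^{1/p^m}$ has bounded denominators. At the chosen place above $p$ this is our hypothesis. At the other places above $p$ it follows because the span of the coordinates of $v$ is Galois stable. At a place not above $p$ it follows from Weierstrass preparation, since $u$ has bounded denominators, its zeros have multiplicity divisible by $p^m$, and principal units are $p^m$-th powers. At almost all places $u$ is a power of $q$ times a unit, and no denominator occurs.

By (CDT) the torsor splits on a congruence cover. After shrinking the level at $p$, it therefore comes from a character of the intersection of the tame level with $\SL_2(\A_f^p)$. This group has finite abelianization. So a non-zero integer independent of $m$ kills $v'\bmod p^m$, and $v'=0$. This contradicts $v\neq0$.
\end{proof}

\section{An explicit reciprocity law}

Let $\Delta,\Delta'$ be discs with centres $b,b'\in\Q_p$, such that $|b-b'|$ exceeds $p^2$ times both radii. The kernel $(xy'-x'y)^{-1}$ defines a pairing $\cl D_\Delta(1)\otimes\cl D_{\Delta'}(1)\to\Q_p(1)$. Let
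\[ c\in H^1(Y_U,\cl D_\Delta(1)\otimes W),\qquad c'\in H^1(Y_U,\cl D_{\Delta'}(1)). \]
Since $Y_U$ is an affine curve, $c\cup c'$ gives a class
\[ \kappa(c,c')\in H^1\bigl(\Q,H^1(Y_{U,\bar\Q},\Q_p(1))\otimes W\bigr). \]
Its dual exponential at $p$ is a form of weight two with coefficients in $D(W)$. We compute it on the Tate curve.

\subsection{A local computation}

Let $\cl K$ be the $p$-adic completion of $R$, a complete discretely valued field. Let $\mathbf C$ be the completion of its algebraic closure. By Hyodo \cite{Hy}, $H^1(\cl K,\mathbf C(1))=\cl K\nu$, and the Kummer class of $u$ maps to $(q\frac d{dq}\log u)\nu$.

For $j=1,2$, let $\mathbf D_j$ be the Banach dual of the analytic functions on the disc obtained by multiplying the radius of $\Delta$ by $p^j$. The map $\cl D_\Delta\to\mathbf D_1$ is continuous for the norm. By \eqref{tate}, $G_{\cl K}$ acts on the coordinate $x$ of the disc by affine maps. The formula
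\[ \varepsilon_b(\sigma):\phi\longmapsto\int_b^{\sigma b}\phi(x)\,dx \]
defines a cocycle with values in $\mathbf D_1(1)$, whose total mass $\sigma b-b$ is cohomologous to $\nu$.

\begin{lemma}\label{local}
For large $n$ and $L$, one has $c=\mathbf a(c)\,\varepsilon_b$ in $H^1(\cl K,\mathbf D_2(1)\widehat\otimes\mathbf C)\otimes W$.
\end{lemma}

\begin{proof}
By Hyodo's theorem, $c-\mathbf a(c)\varepsilon_b$ is represented by a cocycle with values in the part of $\mathbf D_1(1)\widehat\otimes\mathbf C$ of total mass zero. Let $\cl K'$ and $\cl K_\infty$ be the completions of $\cl K(\mu_{p^\infty})$ and $\cl K(\mu_{p^\infty},q^{1/np^\infty})$. The field $\cl K_\infty$ is perfectoid and its Galois group acts trivially on $\mathbf D_1$. By Tate's almost \'etale descent, we may assume that the cocycle vanishes on this group and takes values in $\mathbf D_1\widehat\otimes\cl K_\infty$, still with mass zero.

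Let $\tau$ be a topological generator of the Galois group of the Kummer tower over $\cl K'$. The field $\cl K_\infty$ is the orthogonal sum of the lines $\cl K'q^{j/n}$, for $j\in\Z[1/p]\cap[0,1)$. On such a line $\tau$ acts by a $p$-power root of unity, which is non-trivial if $j\neq0$. On the $\mathbf D_i$ it acts by a small translation, so we may assume that $\|\tau-1\|<|\zeta_p-1|$ there. Hence $\tau-1$ is invertible, with uniformly bounded inverse, on the summands with $j\neq0$.

On the summand $j=0$, the operator $\tau-1$ is an automorphism times the transpose of $d/dx$. It is therefore injective, and its image on $\mathbf D_2$ contains the elements of $\mathbf D_1$ of mass zero. So over $\mathbf D_2$ we can make the cocycle vanish on $G_{\cl K'}$. It then takes values in the $\tau$-invariants, which are zero.
\end{proof}

\subsection{The reciprocity law}

\begin{teo}\label{reciprocity}
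The $q$-expansion of $\exp^*\kappa(c,c')$ is $\pm\,\mathbf a(c)\,\mathbf a(c')\,dq/q$.
\end{teo}

\begin{proof}
Put $h(u):=u\log(u/(b-b'))$ and $\beta(\sigma):=h(b-\sigma b')$. Then $h''(u)=1/u$ and $h(tu)=th(u)+tu\log t$. Therefore
\[ (\varepsilon_b\cup\varepsilon_{b'})(\sigma,\sigma')=\int_b^{\sigma b}\!\!\int_{\sigma b'}^{\sigma\sigma'b'}\frac{dx'\,dx}{x-x'}
=\log\cyc(\sigma)\cdot\cyc(\sigma)(\sigma'b'-b')-d\beta(\sigma,\sigma'). \]
By Lemma \ref{local}, the image of $c\cup c'$ in $H^2(\cl K,\mathbf C(1))\otimes W$ is $\mathbf a(c)\mathbf a(c')\log\cyc\cup\,\nu$.

The map $H^1(Y_{U,\bar\Q},\Q_p(1))\to H^1(\cl K\bar L,\mathbf C(1))=(\cl K\widehat\otimes_L\C_p)\nu$ is the Hodge--Tate map followed by $q$-expansion, as both are given by $d\log$ on Kummer classes. The Hodge--Tate map sends a Galois cohomology class $\kappa$ to $\exp^*(\kappa)\log\cyc$ \cite[Ch.~II, \S1]{Ka93}. Since $H^1(L,\cl K\widehat\otimes_L\C_p)=\cl K\log\cyc$, the theorem follows from the functoriality of the Hochschild--Serre edge map.
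\end{proof}

Let $W$ and $w$ be as in Proposition \ref{weight-one}. Let $\cl F^w\subset H^1(\Q_p,X)$ be the preimage under $\exp^*$ of the line spanned by $\omega_E\otimes w$. It is saturated, and $\cl F^w/H^1_f$ is free of rank one. For an admissible system, let $\CC^w$ be the corresponding limit complex. The triangle $\CC\to\CC^w\to\Lambda[-1]$ gives an exact sequence
\begin{equation}\label{sequence}
H^1(\CC^w)\longrightarrow\Lambda\overset\partial\longrightarrow H^2(\CC)\longrightarrow H^2(\CC^w).
\end{equation}

\begin{coro}\label{kills}
The ideal $\fr a\theta$ kills $\partial(1)$ in $H^2(\CC)[1/p]$.
\end{coro}

\begin{proof}
Take the depleted vectors $g$ of Lemma \ref{test}(2), and classes $c$ for them on a common disc $\Delta$. Choose a distant disc $\Delta'$, and complete the $g$ to data $(g,\varphi,\lambda)$ with $\varphi_p$ supported in the cone over $\Delta'$. Form $\kappa(\mathbf n_Qc,c_{\varphi_Q})$, extending Proposition \ref{siegel} by linearity. Take its trace to $Y_U\otimes\Q(\mu_Q)$ as in \S\ref{test-subsec}.

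The form $\lambda$ is induced by a fixed combination of correspondences from $Y_U$ to $E$. Apply this combination and sum over the data. Shapiro's lemma gives a class $\kappa_n\in H^1(\Q,X_{\Gamma_n})$, after clearing a denominator independent of $n$. By Theorem \ref{reciprocity} and \eqref{rankin},
\[ \exp^*\kappa_n=\alpha\,\theta_{\Gamma_n}\,\omega_E\otimes w \]
up to a unit of $\OO[\Gamma_n]$, with $\alpha\neq0$ independent of $n$.

For $v\nmid pQ_n$, no Frobenius eigenvalue on $H^1(I_v,X)[1/p]$ is a root of unity, by purity. So $\kappa_n$ is unramified outside $S$ and $Q_n$, and a fixed multiple of it satisfies the conditions at $S\smallsetminus\{p\}$ and $\infty$. Modulo any open ideal of $\Lambda$, the conditions at $Q_n$ hold for almost all $n$ after multiplication by $\fr a$. The claim follows from \eqref{sequence}.
\end{proof}

\section{Obstructions to lifting Selmer classes}\label{obs-sec}

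Fix an admissible system. Let $\CC$ be the limit of any of the Selmer complexes of Section \ref{selmer-sec}, including those attached to a constituent $Y$, for which $X$ is to be read as $Y$. Let $B$ and $\fr q$ be of one of the following types:
\begin{itemize}
\item $\fr q=(\varpi)$ and $B=\Lambda/\varpi^a$, with $a=1$ in the case of $Y$;
\item $\fr q$ is a prime containing neither $p$ nor all the $\gamma_i^2-1$, and $B=\Lambda/\fr q$.
\end{itemize}
In either case fix $i$ with $\gamma_i^2-1\notin\fr q$, and an admissible $\sigma_0$ with $P_{\sigma_0}\notin\fr q$. Let $\cl S$ be the set of elements $[g,g']\sigma_0$ with $g,g'\in\cl N$. They are admissible and have the same $P_\sigma$.

Let $y\in H^1(\CC\otimes B_{\fr q})$. After clearing denominators, it gives cocycles $y_n$ of $G_{SQ_n}$ with values in $X\otimes B_n$, where the finite quotients $B_n$ of $B$ tend to $B$. Their limit is a cocycle of $\cl G$. Its restriction to $\cl N$ is an equivariant homomorphism. Write $\langle y\rangle\subset X\otimes B_{\fr q}$ for the span of $y(\cl N)$; it is stable under the action of $G_\Q$ on $X$. Define $\langle s\rangle\subset X^*\otimes B_{\fr q}$ in the same way for $s\in H^1(\CC^*\otimes B_{\fr q})$.

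The element $z_i$ is central in $\cl G/\cl N$, and $z_i-1$ acts invertibly. So if $\langle y\rangle=0$, then $y$ has trivial image in Galois cohomology, and likewise for $s$. By Lemma \ref{basic},
\begin{equation}\label{inject}
\langle s\rangle=0\ \Longrightarrow\ s=0,\qquad\quad\langle y\rangle=0\ \Longrightarrow\ 2\fr a\,y=0,
\end{equation}
the second implication being for the complexes attached to $X$.

Enlarge the system by $\sigma_1,\dots,\sigma_e\in\cl S$, so that $\Lambda'=\Lambda[\![t_1,\dots,t_e]\!]$. By \eqref{triangle}, $\CC'\otimes B_{\fr q}=\CC\otimes B_{\fr q}$. Given $c_1,\dots,c_e\in B_{\fr q}$, map $\Lambda'$ to $B_{\fr q}[\epsilon]/(\epsilon^2)$ by $t_j\mapsto c_j\epsilon$. We say that $y$ \emph{lifts along} $(c_j)$ if it comes from $H^1(\CC'\otimes B_{\fr q}[\epsilon])$.

\begin{prop}\label{obstruction}
Let $y_1,\dots,y_d$ and $s$ be classes as above. There are functions $\beta_1,\dots,\beta_d:\cl S\to B_{\fr q}$ with the following properties.
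\begin{enumerate}
\item If $\sum_mb_m\beta_m=0$ with $b_m\in B_{\fr q}$, then $\langle\sum_mb_my_m\rangle$ is orthogonal to $\langle s\rangle$.
\item For any $\sigma_1,\dots,\sigma_e\in\cl S$, the corresponding enlargement can be chosen so that $\sum_jc_j\beta_m(\sigma_j)=0$ whenever $y_m$ lifts along $(c_j)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $y$ be one of the $y_m$. Multiplying by a power of $P_{\sigma_0}$ and changing the cocycle by a coboundary, we may assume that $y_n(\sigma_{0,n})=0$. Then $y_n(\sigma_n)=0$ for all $\sigma\in\cl S$.

By Lemma \ref{basic}(2), the class $y_n\cup s_n\in H^2(G_{SQ_n},B_n(1))$ is locally trivial everywhere. It is therefore trivial, by the Hasse principle for the Brauer group and the vanishing of the class group of $\Q$. Choose a cochain $\beta_n$ with $d\beta_n=y_n\cup s_n$. Fix a basis of $\Z_p(1)$ and let $\beta$ be the limit of the $\beta_n$. For $g,g'\in\cl N$ the coboundary relation gives
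\[ \beta([g,g']\sigma_0)-\beta(\sigma_0)=y(g')\cdot s(g)-y(g)\cdot s(g'). \]
Under the hypothesis of (1), the right hand side vanishes for $y=\sum b_my_m$. Replace $g$ by $z_igz_i^{-1}$. This multiplies its two terms by $\gamma_i^{-1}$ and $\gamma_i$ respectively. As $\gamma_i^2-1$ is invertible, both terms vanish. This proves (1).

For (2), choose the new prime $\ell_j=\ell_{j,n}$ with Frobenius $\sigma_{j,n}$ in a finite extension through which all the cochains factor. Let $\xi_j$ be the new additive character, normalized by the fixed basis of $\Z_p(1)$. Put $\xi:=\sum c_j\xi_j$. Suppose that $y$ lifts. Clear denominators, reduce modulo an open ideal, and take $n$ in a suitable member of the ultrafilter. The lift is a cocycle $y+\epsilon y'$ with $dy'=-\xi\cup y$. Hence
\[ y'\cup s-\xi\cup\beta \]
is a global $2$-cocycle, and its local invariants add up to zero.

At a place of $S$, $Q_n$ or $\infty$ the character $\xi$ is trivial. There $y'$ satisfies the same local condition as $y$, so the invariant vanishes. At $\ell_j$ the cocycle $y$ vanishes identically. So $y'$ is a local cocycle, whose class is killed by a fixed power of $P_{\sigma_0}$, and $\beta$ is an unramified homomorphism. The invariant of $\xi\cup\beta$ at $\ell_j$ is $\pm c_j\beta(\sigma_j)$, with a sign independent of $j$. Summing and passing to the limit proves (2).
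\end{proof}

\section{Bounding the Selmer group}

In \S\S\ref{mu-subsec} and \ref{div-subsec}, $W$ is a lattice in $\varrho$. If $\varrho$ is reducible, we assume that $W$ is the direct sum of two lattices of rank one. We write $W=\bigoplus W_i$, with one or two summands.

\subsection{The power of $p$ in $\delta$}\label{mu-subsec}

\begin{prop}\label{mu-delta}
Every admissible system has an enlargement for which $\delta\neq0$ and $\mu(\delta)\leq8\ord(2c_Ep^2)$, with $\mu(\delta)=0$ if $p\nmid2c_EN$ is unramified in $H$. The same then holds for all further enlargements.
\end{prop}

\begin{proof}
Let $\fr q=(\varpi)$ and $B=\Lambda/\varpi^a$. For a complex $\CC$ as in Section \ref{obs-sec}, let $h$ be the length of $H^1(\CC\otimes B_{\fr q})$. Enlarge the system by one $\sigma$, and let $B'$ be the localization of $\Lambda'/\varpi^a$ at $(\varpi,t)$. The module $V:=H^1(\CC'\otimes B')$ embeds in a free module, so
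\[ h'=\len V[1/t]=\len V/tV. \]
Moreover $V/tV$ embeds in $H^1(\CC\otimes B_{\fr q})$, and the classes in its image lift. Thus $h'\leq h$, with strict inequality if some class does not lift. Choose an enlargement minimizing $h$, simultaneously for the finitely many complexes used below. By Proposition \ref{obstruction} with $d=e=1$,
\begin{equation}\label{orth}
\langle y\rangle\perp\langle s\rangle\qquad\text{for all $y$ and $s$.}
\end{equation}

First apply this to $R\Gamma_c$ of a constituent $Y$, with $a=1$. Since $Y$ is irreducible, either all $s$ vanish or all $\langle y\rangle$ vanish. In the first case $H^2=0$. In the second, $H^1$ comes from the local invariants at $p$ and $\infty$, as those at the other places vanish over $B_{\fr q}$. In both cases $\dim H^2=\dim H^1\leq2\dim Y$. Let $\CC_i$ be the complex of $X_i:=T\otimes W_i$. Its $H^2$ is a quotient of $H^2_c$. By d\'evissage, $H^2(\CC_i)_{\fr q}$ has at most $2\rk X_i$ generators.

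Next apply \eqref{orth} to $\CC_i$, with $c$ as in Lemma \ref{image} and $a=\ord(2c)+1$. Suppose that $2c$ does not kill $H^2(\CC_i)_{\fr q}$. By the theory of elementary divisors there are classes $y$ and $s$ of exact order $\varpi^a$. By \eqref{inject} and Lemma \ref{image}, $\langle y\rangle$ contains $2c\,(X_i\otimes B_{\fr q})$. Then \eqref{orth} and \eqref{inject} give $2cs=0$, a contradiction. Therefore
\[ \mu(\delta(W_i))\leq2\rk X_i\cdot\ord(2c). \]
This proves the general bound. It also proves that $\mu=0$ when $p\nmid2c_E$ and the reductions of the $W_i$ are irreducible. In the remaining unramified case, lift the two constituents of $W/\varpi W$ to characters of order prime to $p$. Apply what we have proved to these characters, and conclude by Lemma \ref{residual}. The last assertion follows from \eqref{restrict}.
\end{proof}

\subsection{The divisibility}\label{div-subsec}

\begin{prop}\label{divides}
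If $\delta\neq0$, then $\theta/\delta\in\Lambda[1/p]$.
\end{prop}

\begin{proof}
Let $\CC_i$ and $\CC_i^w$ be the complexes attached to $W_i$. For a prime $\fr q$ of $\Lambda[1/p]$, let $m(\fr q)$ be the sum of the dimensions of their $H^1$ over the residue field $k(\fr q)$.

Suppose that the proposition is false. Among all enlargements, and all height one primes $\fr P\not\ni p$ at which $\theta/\delta$ has a pole, choose a pair with $m(\fr P)$ minimal. The ring $\Lambda[1/p]$ is Jacobson, and both $\fr a$ and $(\gamma_1^2-1,\gamma_2^2-1)$ have height at least two. So there is a maximal ideal $\fr q\supset\fr P$ of $\Lambda[1/p]$ which contains neither of these ideals and has $m(\fr q)=m(\fr P)$. We claim:
\begin{itemize}
\item[($*$)] Let $\CC$ be $\bigoplus\CC_i$ or one of the $\CC^w_i$, and let $s\in H^1(\CC^*\otimes k(\fr q))$. Every plane in $H^1(\CC\otimes k(\fr q))$ contains a non-zero $y$ with $\langle y\rangle\perp\langle s\rangle$.
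\end{itemize}

Suppose that a plane with basis $y_1,y_2$ violates ($*$). By Proposition \ref{obstruction}(1), the functions $\beta_1,\beta_2$ are linearly independent. Choose $\sigma_1,\sigma_2\in\cl S$ with $\det(\beta_m(\sigma_j))\neq0$, and make the enlargement of Proposition \ref{obstruction}(2). Then there is no $(c_1,c_2)\neq0$ along which both classes lift.

Let $\fr q'\subset\Lambda'$ be the preimage of $\fr q$. By \eqref{restrict}, $\theta'/\delta'$ is not regular at $\fr q'$. So it has a pole along a principal prime $\fr P'\subset\fr q'$. Semicontinuity gives $m(\fr P')\leq m(\fr q')=m(\fr P)$, and minimality forces equality. Consequently the differentials of the minimal models of our complexes over $\Lambda'_{\fr q'}$ vanish modulo $\fr P'$. It is one linear condition on $(c_1,c_2)$ that a generator of $\fr P'$ map to zero in $k(\fr q)[\epsilon]$. Along a non-zero solution every class lifts. This contradiction proves ($*$).

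Apply ($*$) to $\bigoplus\CC_i$. Each $\CC_i$ has Euler characteristic zero. So we can choose $s$ with non-zero $i$-th component whenever $H^1(\CC_i\otimes k(\fr q))\neq0$. The $X_i[1/p]$ are irreducible and pairwise non-isomorphic, so $\langle s\rangle$ contains $X_i^*$ for all such $i$. By \eqref{inject}, no non-zero $y$ has $\langle y\rangle\perp\langle s\rangle$. Thus $H^1$ has dimension at most one. As $\delta\in\fr P$, there is exactly one $i$ with $H^2(\CC_i)_{\fr P}\neq0$.

Now apply ($*$) to $\CC_i^w$, which has Euler characteristic $-1$. If its $H^2$ over $k(\fr q)$ were non-zero, there would be a non-zero $s$ and a plane of classes $y$. This is impossible for the same reason. So $H^2(\CC^w_i)_{\fr P}=0$. By \eqref{sequence} and Corollary \ref{kills}, $H^2(\CC_i)_{\fr P}$ is cyclic and killed by $\theta$. Hence $\theta/\delta$ has no pole at $\fr P$, contrary to the choice of $\fr P$.
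\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $H$ be the splitting field of $\varrho$. If $\varrho$ is reducible, the two eigenspaces of complex conjugation span a split sublattice containing $2W$. By Lemma \ref{euler}(2), passing to it changes the bound by a bounded power of $2$. So we may assume that $W$ is as above.

Choose a system as in Proposition \ref{mu-delta}, and put $u:=\theta/\delta$. By Proposition \ref{divides}, $u\in\Lambda[1/p]$. Since $\theta(0)\neq0$, we get $\delta(0)\neq0$, so $\mathsf e(W)$ is defined. By \eqref{origin},
\[ \ord\cl L(E,\varrho)-\mathsf e(W)=\ord u(0)\geq\mu(u)=\mu(\theta)-\mu(\delta). \]
By Proposition \ref{mu-delta}, $\mu(\delta)$ vanishes unless $p\mid2c_ENM$, and is then at most $24\ord(2c_ENM)$. Together with Proposition \ref{mu-theta}, and after enlarging $C_E$ and $A$, this gives
\begin{equation}\label{final}
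\mathsf e(W)\leq\ord\bigl(C_EM^A\cl L(E,\varrho)\bigr).
\end{equation}
Lemma \ref{euler}(1) completes the proof, after multiplying $C_E$ by $c_E^8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{congruence}]
Use the same $H$, the same $S$ and the same system for $\varrho$ and $\varrho'$, with $\mu(\delta)=0$ for both. Then in both cases $u=\theta^\Sigma/\delta^\Sigma$ lies in $\Lambda$. By \eqref{origin} and Lemma \ref{euler}(1), equality holds in Theorem \ref{main} exactly when $u$ is a unit. Modulo $\varpi$, the two numerators agree by Proposition \ref{integral}. The two denominators are non-zero modulo $\varpi$ and agree up to a unit, by Lemma \ref{residual}. So one quotient is a unit if and only if the other is.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Theorems \ref{fields} and \ref{ascent}]
Put $G:=\Gal(F/K)$ and $n:=\#G$. For a character $\chi$ of $G$, let $\varrho_\chi:=\Ind\chi$, with conductor $M_\chi$ and induced lattice $W_\chi$. Then
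\[ \prod_\chi M_\chi=|d_F|,\qquad\prod_\chi\cl L(E,\varrho_\chi)=|d_F|^{-1/2}\cl L(E/F)\neq0. \]
The lattice $W_F:=\Ind\OO[G]$ contains $\bigoplus W_\chi$, with quotient killed by $n$. By \eqref{final} and Lemma \ref{euler}(2), $\mathsf e(W_F)$ is defined and
\[ \mathsf e(W_F)\leq\sum_\chi\mathsf e(W_\chi)+8n\ord n. \]
By Shapiro's lemma, $\Sel(E,W_F)=\Sel_{p^\infty}(E/F)\otimes\OO$. Now apply Lemma \ref{euler}(1) at every prime. It shows that $E(F)$ and $\Sha(E/F)$ are finite, and that
\[ \#\Sha(E/F)\quad\text{divides}\quad(c_E^8C_E\,n^8)^n\,|d_F|^A\,\cl L(E/F). \]

The convexity bound $L(E,\varrho_\chi,1)\ll NM_\chi$ gives $|\cl L(E/F)|\leq C^n|d_F|^{3/2}$, with $C$ depending only on $E$. The field $K$ has at most $x^4$ characters with $M_\chi\leq x$. Hence at least half of the characters of $G$ have $M_\chi\geq(n/2)^{1/4}$, so that $|d_F|\geq(n/2)^{n/8}$. It follows that $(Cc_E^8C_En^8)^n\ll_E|d_F|^{65}$. This proves the polynomial bound.

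If $p\nmid C_Ed_F$, Lemma \ref{euler} gives the equalities
\[ \ord\Big(\#\Sha(E/F)\prod_wc_w\Big)=\mathsf e(W_F)=\sum_\chi\mathsf e(W_\chi). \]
So \eqref{bsd} follows from \eqref{final}, and it is an equality if and only if Theorem \ref{main} is an equality for every $\varrho_\chi$. The same holds for $F'$. Every character of $G$ is congruent to a character of $\Gal(F'/K)$, so Theorem \ref{ascent} follows from Theorem \ref{congruence}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIS} F. Andreatta, A. Iovita, G. Stevens, \emph{Overconvergent Eichler--Shimura isomorphisms}, J. Inst. Math. Jussieu 14 (2015).

\bibitem{BD} M. Bertolini, H. Darmon, \emph{Iwasawa's main conjecture for elliptic curves over anticyclotomic $\Z_p$-extensions}, Ann. of Math. 162 (2005).

\bibitem{BDR} M. Bertolini, H. Darmon, V. Rotger, \emph{Beilinson--Flach elements and Euler systems II}, J. Algebraic Geom. 24 (2015).

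\bibitem{BLV} M. Bertolini, M. Longo, R. Venerucci, \emph{The anticyclotomic main conjectures for elliptic curves}, arXiv:2306.17784.

\bibitem{BK} S. Bloch, K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, 1990.

\bibitem{BCS} A. Burungale, F. Castella, C. Skinner, \emph{Base change and Iwasawa main conjectures for $\GL_2$}, arXiv:2405.00270.

\bibitem{CDT} F. Calegari, V. Dimitrov, Y. Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. 38 (2025).

\bibitem{CG} F. Calegari, D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).

\bibitem{CL} A. Cauchi, A. Lei, \emph{On analogues of Mazur--Tate type conjectures in the Rankin--Selberg setting}, Publ. Mat. 66 (2022).

\bibitem{CW} P. Colmez, S. Wang, \emph{Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson--Kato}, preprint, 2021.

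\bibitem{Fl} M. Flach, \emph{Euler characteristics in relative $K$-groups}, Bull. London Math. Soc. 32 (2000).

\bibitem{GS} D. Goldfeld, L. Szpiro, \emph{Bounds for the order of the Tate--Shafarevich group}, Compositio Math. 97 (1995).

\bibitem{GV} R. Greenberg, V. Vatsal, \emph{On the Iwasawa invariants of elliptic curves}, Invent. Math. 142 (2000).

\bibitem{Hy} O. Hyodo, \emph{On the Hodge--Tate decomposition in the imperfect residue field case}, J. Reine Angew. Math. 365 (1986).

\bibitem{Ja} H. Jacquet, \emph{Automorphic forms on $\GL(2)$, Part II}, Lecture Notes in Math. 278, 1972.

\bibitem{Ka93} K. Kato, \emph{Lectures on the approach to Iwasawa theory for Hasse--Weil $L$-functions via $B_{\rm dR}$}, Lecture Notes in Math. 1553, 1993.

\bibitem{Ka} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).

\bibitem{KW} C. Khare, J.-P. Wintenberger, \emph{Serre's modularity conjecture (I)}, Invent. Math. 178 (2009).

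\bibitem{KLZ} G. Kings, D. Loeffler, S. L. Zerbes, \emph{Rankin--Eisenstein classes and explicit reciprocity laws}, Camb. J. Math. 5 (2017).

\bibitem{KN} D. Kriz, A. C. Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, preprint, 2023.

\bibitem{LLZ} A. Lei, D. Loeffler, S. L. Zerbes, \emph{Euler systems for Rankin--Selberg convolutions of modular forms}, Ann. of Math. 180 (2014).

\bibitem{LV} M. Longo, S. Vigni, \emph{On the vanishing of Selmer groups for elliptic curves over ring class fields}, J. Number Theory 130 (2010); arXiv:0806.4267.

\bibitem{Ne06} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).

\bibitem{Ne12} J. Nekov\'a\v r, \emph{Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two}, Canad. J. Math. 64 (2012).

\bibitem{OA} OpenAI, \emph{Exact Birch--Swinnerton-Dyer formula from low Selmer corank}, preprint, 2026, github.com/openai/math.

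\bibitem{Pan} L. Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi 10 (2022).

\bibitem{PT} V. Pa\v sk\=unas, S.-N. Tung, \emph{Finiteness properties of the category of mod $p$ representations of $\GL_2(\Q_p)$}, Forum Math. Sigma 9 (2021).

\bibitem{Se} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972).

\bibitem{Sh} G. Shimura, \emph{The special values of the zeta functions associated with cusp forms}, Comm. Pure Appl. Math. 29 (1976).

\bibitem{SU} C. Skinner, E. Urban, \emph{The Iwasawa main conjectures for $\GL_2$}, Invent. Math. 195 (2014).

\bibitem{Sw} N. Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.

\end{thebibliography}

\end{document}
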